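\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Zhat}{\widehat{\ZZ}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Hh}{\mathrm{H}}
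\newcommand{\et}{\textup{\'et}}
\newcommand{\proet}{\textup{pro\'et}}
\newcommand{\Picond}{\Pi_\infty^{\mathrm{cond}}}
\newcommand{\Pitilde}{\widetilde{\Pi}}
\newcommand{\Piet}{\widehat{\Pi}_\infty^{\et}}
\newcommand{\picond}{\pi^{\mathrm{cond}}}
\newcommand{\piet}{\pi^{\et}}
\newcommand{\Cs}{\mathrm{C}^{\blacksquare}}
\newcommand{\Hs}{\mathrm{H}^{\blacksquare}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\iRHom}{\mathrm{R}\underline{\mathrm{Hom}}}
\newcommand{\Extr}{\mathbf{Extr}}
\newcommand{\Functs}{\mathrm{Fun}^{\mathrm{cts}}}
\newcommand{\isom}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}

\title{\Large \'Etale homotopy types are plus constructions\\ of condensed fundamental groups}
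\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a normal integral scheme that is affine or quasiprojective, in any characteristic. We prove that the universal cover of the condensed homotopy type of $X$ has the solid homology of a point. Thus $X$ is a cohomological $K(\pi,1)$ for its condensed fundamental group. Its \'etale and $\ell$-adic cohomology is group cohomology, its derived $\QQ_\ell$-local systems are perfect complexes with an action of the group, and its \'etale homotopy type is a plus construction of the classifying anima of the group.

In particular, all higher \'etale homotopy groups of $X$ are recovered from the closure of the identity in the condensed fundamental group, whereas the higher condensed homotopy groups map to them by zero. The proof combines a moving lemma for finite covers with the theorem of Nikolov and Segal on commutators in profinite groups.
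\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}

A connected scheme is a $K(\pi,1)$ if its cohomology with coefficients in finite local systems is the cohomology of its \'etale fundamental group. Artin showed that smooth varieties in characteristic $0$ have this property Zariski locally \cite[Expos\'e XI]{SGA4}, and Achinger showed that every connected affine $\FF_p$-scheme has it \cite{Achinger}. In general it is exceptional. The projective line is simply connected and has nonzero $\Hh^2$, and so does the smooth affine quadric surface over $\CC$. This is why one needs the \'etale homotopy type of Artin--Mazur \cite{AM} and not only its fundamental group.

The \emph{condensed homotopy type} $\Picond(X)$ refines the \'etale homotopy type so as to classify derived $\QQ_\ell$-local systems. It was proposed in \cite{BS,Exodromy,HRS} and studied systematically by Haine, Holzschuh, Lara, Mair, Martini, and Wolf \cite{HHLMMW}. They found that its fundamental group is much larger than expected: even $\picond_1(\Aff^1_\CC)$ is nontrivial \cite[Corollary 7.8]{HHLMMW}. They also found how to remove the excess. If $X$ is qcqs, irreducible, and geometrically unibranch, there is an exact sequence of condensed groups
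\begin{equation}\label{eq:qs}
1\longrightarrow \overline{\{1\}}\longrightarrow \picond_1(X,\bar x)\longrightarrow \piet_1(X,\bar x)\longrightarrow 1,
\end{equation}
where $\overline{\{1\}}$ is the closure of the identity \cite[Theorem 1.10 and \S7.2]{HHLMMW}.

This leaves two basic questions. What does the subgroup $\overline{\{1\}}$ measure? And what is the analogue of \eqref{eq:qs} for the whole homotopy type? The warning at the end of \cite[\S7.3]{HHLMMW} rules out the obvious answer to the second question, since condensed anima have no well-behaved quasiseparated quotient.

In this article we answer both. We show that, from the point of view of cohomology, \emph{every} normal affine or quasiprojective variety is a $K(\pi,1)$ for the condensed fundamental group. The subgroup $\overline{\{1\}}$ then accounts for all of the higher \'etale homotopy theory of $X$.

\subsection{Results about the universal cover}

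A scheme is \emph{AF} if each of its finite subsets lies in an affine open. This holds for affine schemes, for quasiprojective schemes over any ring, and more generally in the presence of an ample line bundle. We call a condensed anima $E$ \emph{acyclic} if the derived solidification of $\ZZ[E]$ is $\ZZ$. Such an $E$ has the cohomology of a point with coefficients in any solid abelian group, for instance in any discrete group, in $\ZZ_\ell$, or in $\QQ_\ell$.

\begin{theorem}[acyclicity of the universal cover, Theorem \ref{thm:acyclic}]\label{intro:acyclic}
Let $X$ be a quasicompact, irreducible, geometrically unibranch AF scheme, let $\bar x\to X$ be a geometric point, and write $\pi=\picond_1(X,\bar x)$. Then the fiber of
\[ \Picond(X)\longrightarrow \B\pi \]
is acyclic.
\end{theorem}

There is no noetherian hypothesis, and no restriction on the residue characteristics or on the coefficients.

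\begin{theorem}[the $K(\pi,1)$ property, Theorem \ref{thm:Kpi1}]\label{intro:Kpi1}
Let $X$ and $\pi$ be as in Theorem \ref{intro:acyclic}.
\begin{enumerate}
\item For every solid abelian group $M$ with a $\pi$-action, with associated pro\'etale sheaf $\mathcal M$, we have
\[ \Hh^*(\B\pi,M)\isom \Hh^*(X_{\proet},\mathcal M). \]
\item Let $\Lambda$ be a condensed ring whose underlying condensed group is solid, such as $\ZZ/n$, $\ZZ_\ell$, $\QQ_\ell$, or $\overline{\QQ}_\ell$. Then the $\infty$-category $\mathrm D_{\mathrm{lis}}(X_{\proet};\Lambda)$ of lisse complexes is equivalent to the $\infty$-category of perfect $\Lambda$-complexes with a $\pi$-action.
\end{enumerate}
\end{theorem}

\begin{example}
By \eqref{eq:qs}, the group $\picond_1(\PP^n_\CC)$ has no nontrivial quasiseparated quotient. Nevertheless, its cohomology ring with $\ZZ_\ell$-coefficients is $\ZZ_\ell[h]/(h^{n+1})$, with $h$ in degree $2$. The nontrivial group $\picond_1(\Aff^1_\CC)$ has an acyclic classifying anima.
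\end{example}

\subsection{Results about the \'etale homotopy type}

In topology, a map with acyclic fiber is the same thing as Quillen's plus construction along the kernel of the induced map of fundamental groups. Kan and Thurston proved that every connected space is a plus construction of the classifying space of some group \cite{KT}. For the profinite \'etale homotopy type $\Piet(X)$, the condensed fundamental group plays this role.

\begin{theorem}[plus construction, Theorems \ref{thm:comparison} and \ref{thm:plus}]\label{intro:plus}
Let $X$ and $\pi$ be as in Theorem \ref{intro:acyclic}. The comparison map factors uniquely as
\[ \Picond(X)\longrightarrow \B\pi\longrightarrow \Piet(X). \]
Both maps have acyclic fibers, and the second exhibits $\Piet(X)$ as the profinite completion of $\B\pi$. The composite has acyclic fiber for every qcqs, irreducible, geometrically unibranch scheme, AF or not.
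\end{theorem}

This is the extension of \eqref{eq:qs} to homotopy types. It has the following consequences for homotopy groups.

\begin{corollary}[Corollary \ref{cor:homotopy}]
Let $X$ and $\pi$ be as in Theorem \ref{intro:acyclic}, and let $n\geq 2$.
\begin{enumerate}
\item The comparison homomorphism $\picond_n(X,\bar x)\to\piet_n(X,\bar x)$ is zero.
\item The group $\piet_n(X,\bar x)$ is the $n$-th homotopy group of the profinite completion of $\B\overline{\{1\}}$.
\item The scheme $X$ is an \'etale $K(\pi,1)$ if and only if $\B\overline{\{1\}}$ is acyclic.
\end{enumerate}
\end{corollary}

Finally, one cannot replace `acyclic' by `contractible' in Theorem \ref{intro:acyclic}.

\begin{theorem}[Theorem \ref{thm:pi2}]
The underlying group of $\picond_2(\Aff^1_\CC,\bar x)$ is uncountable.
\end{theorem}

\begin{remark}
Theorem \ref{intro:acyclic} fails for the affine line with a doubled origin (Example \ref{ex:doubled}), so the AF hypothesis cannot be dropped. We do not know whether it can be weakened to separatedness, nor whether the unibranch hypothesis is necessary.
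\end{remark}

\subsection{Related work}

Besides the theorems of Artin and Achinger, the closest earlier $K(\pi,1)$ results that we know are those of Schmidt for open subschemes of spectra of number rings \cite{Schmidt}. All of these concern profinite fundamental groups, for which Theorem \ref{intro:Kpi1} is false. The underlying group of $\picond_1$ was described in terms of inertia for localizations of $\Aff^1_\CC$ in \cite[\S7.1]{HHLMMW}, and for all Dedekind domains by Mair \cite{Mair}. Proposition \ref{prop:cover} extends this description; its proof is Armstrong's argument for orbit spaces \cite{Armstrong}. Carmeli and Kaminski \cite{CK} study the localization of condensed anima at solid homology equivalences. In their language, Theorem \ref{intro:acyclic} says that the universal cover has trivial solidification. We do not use their results.

The ideas behind the moving lemma of \S\ref{sec:moving} have several sources. Killing cohomology by finite covers goes back to Gabber \cite{Gabber}; see also Bhatt \cite{Bhatt}. Producing multisections from line bundles on a compactification is a technique of Moret-Bailly \cite{MB} and Gabber--Liu--Lorenzini \cite{GLL}. From Achinger \cite{Achinger} we borrow the use of henselian pairs to pass to a smooth ambient scheme, as well as the device of making an \'etale map finite by adding a large $p$-th power; compare also Kedlaya \cite{Kedlaya}. Our other main input is a theorem of Nikolov and Segal \cite{NS}, which depends on the classification of finite simple groups.

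\subsection{Linear overview}

In \S\ref{sec:prelim} we state the results that we quote and prove some formal properties of acyclic maps. In \S\ref{sec:moving} we show that a cohomology class on an affine scheme can be killed by a finite cover that is \'etale over any prescribed finite set of points.

Section \ref{sec:cover} proves Theorem \ref{intro:acyclic}. Say that $X$ is normal, and let $\bar X$ be its normalization in a separable closure of its function field, with Galois group $G$. Informally, the universal cover is the quotient of $\bar X$ by the subgroup $N\subset G$ abstractly generated by inertia. This subgroup is usually not closed, so the quotient is not a scheme. However, the Nikolov--Segal theorem shows that $N$ is the union of the \emph{closed} subgroups $H$ generated by finitely many inertia elements, with bounds that are uniform in profinite families. The moving lemma shows that each scheme $\bar X/H$ has no higher cohomology. A colimit over these families finishes the proof.

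In \S\ref{sec:consequences} we deduce the remaining results and give the two examples.

\subsection{Conventions}

We follow the notation of \cite{HHLMMW}, and, as explained there, leave a cutoff cardinal implicit. We write $\Extr$ for the category of extremally disconnected profinite sets, which are the projective compact Hausdorff spaces. A condensed anima is a presheaf of anima on $\Extr$ that preserves finite products. Limits, sifted colimits, and homotopy groups are computed pointwise on $\Extr$. We write $|Z_\bullet|$ for the colimit of a simplicial object, and $\Cont(Z,A)$ for the locally constant functions from a profinite set $Z$ to an abelian group $A$. Cohomology of schemes is \'etale cohomology unless we say otherwise. The letter $\ell$ denotes an arbitrary prime, not assumed to be invertible.

\section{Preliminaries}\label{sec:prelim}

This section collects what we need about the condensed homotopy type (\S\ref{subsec:cht}), solid homology (\S\ref{subsec:solid}), and profinite groups (\S\ref{subsec:NS}).

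\subsection{Recollection on the condensed homotopy type}\label{subsec:cht}

\begin{recollection}[{\cite[\S\S2.2 and 3]{HHLMMW}}]\label{rec:cht}
Let $X$ be a qcqs scheme.
\begin{enumerate}
\item If $W_\bullet\to X$ is a pro\'etale hypercover by w-contractible affine schemes, then $\Picond(X)\simeq|\pi_0(W_\bullet)|$.
\item The functor $\Picond$ sends universal homeomorphisms to equivalences.
\item Profinite anima form a full subcategory of condensed anima that is closed under limits. The condensed homotopy groups of a profinite anima are its profinite homotopy groups. The inclusion has a left adjoint, \emph{profinite completion}, which sends $\Picond(X)$ to $\Piet(X)$. The unit is the \emph{comparison map}.
\end{enumerate}
\end{recollection}

\begin{recollection}[{\cite[Proposition A.1]{HRS}}]\label{rec:lisse}
For a condensed ring $\Lambda$, let $\mathbf{Perf}_\Lambda$ be the condensed $\infty$-category $S\mapsto\Perf_{\Lambda(S)}$. For every qcqs scheme $X$ there is an equivalence
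\[ \Functs(\Picond(X),\mathbf{Perf}_\Lambda)\simeq \mathrm D_{\mathrm{lis}}(X_{\proet};\Lambda), \]
where the right-hand side consists of the dualizable complexes of $\Lambda$-modules on $X_{\proet}$. By a \emph{perfect $\Lambda$-complex with an action} of a condensed group $\pi$ we mean an object of $\Functs(\B\pi,\mathbf{Perf}_\Lambda)$.
\end{recollection}

\subsection{Solid homology and acyclic maps}\label{subsec:solid}

\begin{recollection}[{\cite[Lectures V and VI]{Scholze}}]\label{rec:solid}
For a condensed anima $E$, let $\Cs(E)=\ZZ[E]^{\mathrm L\blacksquare}$ be the derived solidification of $\ZZ[E]$, and let $\Hs_n(E)$ be its homology groups. The functor $\Cs$ takes values in connective complexes of solid abelian groups. It preserves colimits and sends finite products to derived solid tensor products, which we denote by $\otimes$. For a solid abelian group $M$ we have $\RG(E,M)\simeq\RHom(\Cs(E),M)$. For a profinite set $Z$ we have
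\[ \Cs(Z)\simeq\iRHom(\Cont(Z,\ZZ),\ZZ). \]
Hence, for a simplicial profinite set $Z_\bullet$, the complex $\Cs(|Z_\bullet|)$ is the derived dual of the complex of discrete groups $\Cont(Z_\bullet,\ZZ)$.
\end{recollection}

\begin{definition}
A condensed anima $F$ is \emph{acyclic} if $\Cs(F)\to\Cs(*)=\ZZ$ is an equivalence. A map $E\to B$ with connected target is \emph{acyclic} if its fiber over a point of $B$ is acyclic.
\end{definition}

\begin{lemma}\label{lem:acyclicmaps}
Let $f\colon E\to B$ be an acyclic map to a pointed connected condensed anima, with fiber $F$.
\begin{enumerate}
\item The map $\Cs(E)\to\Cs(B)$ is an equivalence.
\item For every solid abelian group $M$ with an action of $\pi_1(B)$, the map $\RG(B,M)\to\RG(E,f^*M)$ is an equivalence.
\item If $F$ is simply connected, then $\Map(B,A)\to\Map(E,A)$ is an equivalence for every truncated discrete anima $A$. In particular, $f$ becomes an equivalence after profinite completion.
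\end{enumerate}
\end{lemma}

\begin{proof}
Write $B$ as a colimit of objects $S\in\Extr$. As $B(S)$ is connected, each map $S\to B$ is homotopic to the constant map. So the pullback of $f$ to $S$ is the projection $S\times F\to S$, and the pullback of $M$ to $S$ comes from the point. Since colimits are universal, it suffices to prove the three conclusions for this projection. The first two follow from $\Cs(S\times F)\simeq\Cs(S)\otimes\Cs(F)\simeq\Cs(S)$.

For the third, suppose that $A$ is $n$-truncated and use induction on $n$. The case $n\leq1$ holds because $\tau_{\leq1}(S\times F)\simeq S$. For $n\geq2$, the claim holds for $\tau_{\leq n-1}A$, so it suffices to compare the spaces of lifts of a given map $S\to\tau_{\leq n-1}A$. After splitting $S$ into finitely many clopen subsets, this map is constant. The map on spaces of lifts is then
\[ \Map(S,K(M,n))\longrightarrow\Map(S\times F,K(M,n)) \]
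for a discrete abelian group $M$. It is an equivalence because discrete groups are solid.
\end{proof}

\begin{lemma}\label{lem:serre}
Let $F\to E\to B$ be a fiber sequence of condensed anima with $B$ pointed and simply connected.
\begin{enumerate}
\item There is a first quadrant spectral sequence
\[ \Hh_a\big(\Cs(B)\otimes\Hs_b(F)\big)\Longrightarrow\Hs_{a+b}(E). \]
\item If $\Cs(E)\to\Cs(B)$ is an equivalence, then $F$ is acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $R=\Cs(\Omega B)$ is a connective augmented algebra, and $\Hh_0(R)=\ZZ$ since $\Omega B$ is connected. As $E$ is the quotient of $F$ by $\Omega B$, the bar construction gives $\Cs(E)\simeq\ZZ\otimes_R\Cs(F)$ and $\Cs(B)\simeq\ZZ\otimes_R\ZZ$. The algebra $R$ acts on $\Hs_b(F)$ through $\Hh_0(R)=\ZZ$, so $\ZZ\otimes_R\Hs_b(F)\simeq\Cs(B)\otimes\Hs_b(F)$. The Postnikov filtration of the $R$-module $\Cs(F)$ now gives (1).

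For (2), let $Q$ be the cone of the $R$-linear map $\Cs(F)\to\ZZ$. By assumption $\ZZ\otimes_RQ=0$. If $Q$ were nonzero, its lowest nonzero homology group would also be a homology group of $\ZZ\otimes_RQ$. So $Q=0$.
\end{proof}

\subsection{Recollection on profinite groups}\label{subsec:NS}

\begin{recollection}\label{rec:quotients}
Let a profinite group $\Gamma$ act continuously on a profinite set $Z$. Then $Z/\Gamma$ is a profinite set, and $(Z/\Gamma)(S)=Z(S)/\Gamma(S)$ for $S\in\Extr$. Indeed, maps from $S$ lift along the surjections $Z\to Z/\Gamma$ and $\Gamma\times Z\to Z\times_{Z/\Gamma}Z$.
\end{recollection}

For a subset $Z$ of a group, write $Z^{*f}$ for the set of products of $f$ elements of $Z$.

\begin{theorem}[{Nikolov--Segal \cite[Theorems 1.2 and 1.6]{NS}}]\label{thm:NS}
For each $r$ there is an integer $f(r)$ with the following property. Let $H$ be a profinite group with a symmetric set of topological generators $y_1,\dots,y_r$, and let $R\subset H$ be a closed normal subgroup. Then the abstract commutator subgroup $[R,H]$ equals
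\[ \Big(\prod_{j=1}^r\{[x,y_j]\mid x\in R\}\Big)^{*f(r)}. \]
In particular, $[R,H]$ is closed.
\end{theorem}

\begin{corollary}\label{cor:NS}
For each $m$ there is an integer $\mu(m)$ with the following property. If a profinite group $H$ is topologically generated by $c_1,\dots,c_m$, then every element of $H$ is a product of $\mu(m)$ elements, each conjugate in $H$ to an element of one of the procyclic groups $\overline{\langle c_j\rangle}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:NS} with $R=H$ and the generators $c_j^{\pm1}$. The quotient $H/[H,H]$ is an abelian profinite group, so $H=\overline{\langle c_1\rangle}\cdots\overline{\langle c_m\rangle}\,[H,H]$. Each $[x,c_j^{\pm1}]$ is a product of two conjugates of powers of $c_j$. Thus $\mu(m)=m+4mf(2m)$ works.
\end{proof}

\section{A moving lemma for finite covers}\label{sec:moving}

The goal of this section is to kill cohomology classes on affine schemes by finite covers whose branch locus avoids a given finite set.

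\begin{definition}
Let $Y$ be a scheme and $\Sigma\subset Y$ a finite subset. A \emph{$\Sigma$-cover} of $Y$ is a finite locally free surjection $V\to Y$ whose fibers over the points of $\Sigma$ are \'etale.
\end{definition}

A $\Sigma$-cover is \'etale over an open neighborhood of $\Sigma$. If $V\to Y$ is a $\Sigma$-cover and $\Sigma'\subset V$ is the preimage of $\Sigma$, then any $\Sigma'$-cover of $V$ is a $\Sigma$-cover of $Y$.

\begin{proposition}[moving lemma]\label{prop:moving}
Let $Y$ be an affine scheme, $\Sigma\subset Y$ a finite subset, and $\alpha\in\Hh^i(Y,\FF_\ell)$ with $i>0$. Then $\alpha$ vanishes on some $\Sigma$-cover of $Y$.
\end{proposition}

We use two known theorems on \'etale cohomology.

\begin{recollection}\label{rec:gabber}
\begin{enumerate}
\item If $(A,J)$ is a henselian pair, then restriction $\Hh^*(\Spec A,\FF_\ell)\to\Hh^*(\Spec A/J,\FF_\ell)$ is an isomorphism. This is the affine base change theorem of Gabber and Huber \cite{Gabber,Huber}.
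\item If $A$ is absolutely integrally closed, meaning that every nonconstant monic polynomial over $A$ has a root, then $\Hh^i(\Spec A,\FF_\ell)=0$ for $i>0$. Here $A$ need not be a domain. See \cite[\'Etale Cohomology, \S\emph{Absolutely integrally closed vanishing}]{Stacks}.
\end{enumerate}
\end{recollection}

The geometric content of the moving lemma is the next statement. It lets us replace the zero scheme of a monic polynomial by a $\Sigma$-cover, inside any given \'etale neighborhood.

\begin{lemma}\label{lem:multisection}
Let $Y=\Spec A$ be of finite type over $\ZZ$, and let $\Sigma\subset Y$ be a finite set of closed points. Let $f\in A[t]$ be a nonconstant monic polynomial. Let $U\to\Aff^1_Y=\Spec A[t]$ be an \'etale map, with $U$ affine, that is an isomorphism over $\Spec A[t]/(f)$. Then there is a $\Sigma$-cover $V\to Y$ that factors through $U$.
\end{lemma}

\begin{proof}
\emph{Step 1: there is an affine open $U'\subset U$, surjecting onto $Y$, with a finite $Y$-morphism $z\colon U'\to\Aff^1_Y$.}
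By Zariski's main theorem, $U$ is open in a scheme $\bar U$ that is finite over $\PP^1_Y$. The zero scheme $D\subset U$ of $f$ is finite and surjective over $Y$, hence closed in $\bar U$. As $f$ is a nonzerodivisor on $U$, the subscheme $D$ is an effective Cartier divisor on $\bar U$, and $\Ocal(D)|_D$ is trivial. Let $\mathcal I$ be the ideal of the reduced closed subscheme $\bar U\smallsetminus U$, which is disjoint from $D$. We have exact sequences
\[ 0\longrightarrow\mathcal I((m-1)D)\longrightarrow\mathcal I(mD)\longrightarrow\Ocal(mD)|_D\longrightarrow0. \]
Since $D$ is affine, the maps $\Hh^1(\bar U,\mathcal I((m-1)D))\to\Hh^1(\bar U,\mathcal I(mD))$ are surjective. These groups are finite modules over the noetherian ring $A$, so the maps are bijective for large $m$. For such an $m$ there is a section $\sigma$ of $\mathcal I(mD)$ that generates $\Ocal(mD)$ along $D$.

The canonical section $\tau$ of $\Ocal(mD)$ vanishes only along $D$. Hence $\sigma$ and $\tau$ define a proper morphism $\bar U\to\PP^1_Y$. Let $U'$ be the nonvanishing locus of $\sigma$ as a section of $\Ocal(mD)$. Then $D\subset U'\subset U$. The scheme $U'$ is affine, being the nonvanishing locus of a section of a line bundle on the affine scheme $U$. The map $z=\tau/\sigma\colon U'\to\Aff^1_Y$ is a base change of $\bar U\to\PP^1_Y$. It is therefore proper and affine, hence finite.

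\emph{Step 2: construction of $V$.}
By Step 1, the function $t$ on $U'$ satisfies an equation
\[ t^n+a_1(z)t^{n-1}+\dots+a_n(z)=0, \]
where $n\geq1$ and the $a_j$ are polynomials over $A$. The residue fields of the points of $\Sigma$ are finite. Choose a positive integer $e$ that is divisible by their characteristics and larger than the degrees of the $a_j$, and put
\[ h=t+z^e\colon U'\longrightarrow\Aff^1_Y. \]
Substituting $t=h-z^e$ gives an equation for $z$ over $A[h]$ with leading term $\pm z^{en}$. So $h$ is finite. Over each point of $Y$, the map $h$ is a finite morphism from a nonempty smooth curve to the affine line, hence flat and surjective. By the fibral flatness criterion, $h$ is finite locally free and surjective. On the fibers over $\Sigma$ we have $dh=dt$, which vanishes nowhere because $t$ is \'etale. Thus $h$ is \'etale on these fibers, and $V=h^{-1}(0)$ is a $\Sigma$-cover of $Y$.
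\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moving}]
Write $Y=\Spec A$. By a \emph{tower of length $r$} over $A$ we mean a sequence $A=A_0\to A_1\to\dots\to A_r$ in which each $A_j$ is the quotient of $A_{j-1}[t_j]$ by a nonconstant monic polynomial. If we adjoin roots of all such polynomials over $A$ and repeat this countably many times, we obtain an absolutely integrally closed $A$-algebra that is a filtered colimit of towers. By Recollection \ref{rec:gabber}(2), the class $\alpha$ vanishes on a tower. We prove the proposition for all $(Y,\Sigma,\alpha)$ at once, by induction on the length $r$ of this tower. If $r=0$, take $V=Y$.

Let $r\geq1$. The class, the tower, and the vanishing descend to a finitely generated subring of $A$. A solution over that subring, for the image of $\Sigma$, pulls back to a solution over $A$. So we may assume that $A$ is of finite type over $\ZZ$. Replacing each point of $\Sigma$ by a specialization, we may also assume that $\Sigma$ consists of closed points.

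Write $A_1=A[t]/(f)$. Lifting the remaining monic polynomials one at a time gives a tower $A[t]\to B$ of length $r-1$ with $B/fB=A_r$. Let $A[t]^{\mathrm h}$ be the henselization of $A[t]$ along $(f)$. The finite $A[t]^{\mathrm h}$-algebra $B\otimes_{A[t]}A[t]^{\mathrm h}$ is henselian along $(f)$, with quotient $A_r$. By Recollection \ref{rec:gabber}(1), the class $\alpha$ vanishes on it. Therefore $\alpha$ vanishes on $U\times_{\Aff^1_Y}\Spec B$ for some $U$ as in Lemma \ref{lem:multisection}.

Let $V\to Y$ be the $\Sigma$-cover given by that lemma. Then $\alpha|_V$ vanishes on $V\times_{\Aff^1_Y}\Spec B$, which is a tower of length $r-1$ over $V$. We conclude by applying the inductive hypothesis to $V$ and the preimage of $\Sigma$.
\end{proof}

\section{The universal cover of the condensed homotopy type}\label{sec:cover}

The goal of this section is to prove our main theorem.

\begin{theorem}\label{thm:acyclic}
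Let $X$ be a quasicompact, irreducible, geometrically unibranch AF scheme, and let $\bar x\to X$ be a geometric point. Then the map $\Picond(X)\to\B\picond_1(X,\bar x)$ is acyclic.
\end{theorem}

Note that an AF scheme is separated, since the opens $U\times U$ with $U$ affine cover $X\times X$. The normalization of an irreducible geometrically unibranch scheme is a universal homeomorphism, and it is AF if the original scheme is. By Recollection \ref{rec:cht}(2), we may thus work with normal schemes.

In \S\ref{subsec:inertia} we describe the universal cover in terms of inertia. In \S\ref{subsec:fg} we use the moving lemma to produce many acyclic covers of $X$. In \S\ref{subsec:families} we assemble the universal cover from them.

\subsection{A description via inertia}\label{subsec:inertia}

\begin{notation}\label{ntn:setup}
For the rest of this section, $X$ is a qcqs normal integral scheme. Let $K$ be its function field, $K^s$ a separable closure, and $G=\Gal(K^s/K)$. For a closed subgroup $H\subset G$, let $X_H$ be the normalization of $X$ in $(K^s)^H$, and put $\bar X=X_{\{1\}}$. The \emph{inertia group} $I_y$ of a point $y\in\bar X$ consists of the elements of $G$ that fix $y$ and act trivially on its residue field. We write
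\[ I=\bigcup_{y\in\bar X}I_y\subset G \]
for the set of \emph{inertia elements}. It is a union of closed subgroups and is stable under conjugation.

Fix a pro\'etale hypercover $W_\bullet\to X$ such that each $W_n$ is w-contractible and is a cofiltered limit of affine \'etale $X$-schemes \cite[\S\S2.4 and 4.2]{BS}. Let $T_n$ be the set of $X$-morphisms $\Spec K^s\to W_n$. It is a profinite set with a continuous $G$-action, and $T_\bullet$ is a hypercover of the point. In particular, $T_\bullet(S)$ is a contractible Kan complex for each $S\in\Extr$.
\end{notation}

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item For each closed subgroup $H\subset G$ we have $\pi_0(W_\bullet\times_XX_H)=T_\bullet/H$. In particular, $\Picond(X)\simeq|T_\bullet/G|$.
\item The complex $\Cont(T_\bullet/H,\FF_\ell)$ computes $\Hh^*(X_H,\FF_\ell)$, and the complex $\Cont(T_\bullet/H,\QQ)$ is a resolution of $\QQ$.
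\item An element of $G$ lies in $I$ if and only if it fixes a point of $T_0$. In particular, $I$ is closed in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
An affine scheme $V$ that is \'etale over the normal integral scheme $X_H$ is a finite disjoint union of integral schemes dominating $X_H$. So $\pi_0(V)=V(K^s)/H$, and (1) follows by passing to the limit.

The scheme $W_n\times_XX_H$ is integral over $W_n$. Integral morphisms have no higher direct images, and $W_n$ has no higher cohomology. So $\RG(W_n\times_XX_H,\FF_\ell)$ is $\Cont(T_n/H,\FF_\ell)$ in degree $0$. The first claim of (2) now follows because \'etale cohomology agrees with pro\'etale cohomology \cite[Corollary 5.1.6]{BS}, which can be computed by a hypercover. For the second claim, $\Cont(T_\bullet,\QQ)$ is a resolution of $\QQ$, and taking $H$-invariants is exact on $\QQ$-vector spaces that are discrete $H$-modules.

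For (3), recall that if $y\in\bar X$ lies over $x\in X$, then $(\Ocal_{\bar X,y})^{I_y}$ is a strict henselization of $\Ocal_{X,x}$, with fraction field $(K^s)^{I_y}$ \cite[Chapitre X]{Raynaud}. So the inertia groups are exactly the stabilizers of the $K^s$-points of the strict localizations of $X$. Each connected component of $W_0$ is a strict localization of $X$, so the stabilizer of a point of $T_0$ is an inertia group. Conversely, $W_0\to X$ is pro\'etale and surjective, so every strict localization of $X$ maps to $W_0$ over $X$. Hence every inertia group fixes a point of $T_0$. Finally, $I$ is the image of the compact set $\{(g,t)\in G\times T_0\mid gt=t\}$.
\end{proof}

\begin{notation}
For $S\in\Extr$, let $N(S)$ be the subgroup of $G(S)$ abstractly generated by the set $I(S)$ of continuous maps $S\to I$. This defines a normal condensed subgroup $N\subset G$. For a profinite $G$-set $T$, we write $T/N$ for the condensed set $S\mapsto T(S)/N(S)$. We put
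\[ \Pitilde=|T_\bullet/N|. \]
\end{notation}

\begin{proposition}\label{prop:cover}
The condensed anima $\Picond(X)$ is connected, its fundamental group is $G/N$, and its universal cover is $\Pitilde$.
\end{proposition}

\begin{proof}
Fix $S\in\Extr$. If $g\in G(S)$ fixes a simplex of $T_\bullet(S)$, then it fixes a vertex, so $g\in I(S)$ by Lemma \ref{lem:model}(3). Thus $G(S)/N(S)$ acts freely on $T_\bullet(S)/N(S)$. By Recollection \ref{rec:quotients} and Lemma \ref{lem:model}(1), the quotient represents $\Picond(X)(S)$. We obtain a fiber sequence
\[ \Pitilde\longrightarrow\Picond(X)\longrightarrow\B(G/N), \]
and it remains to show that the connected simplicial set $T_\bullet(S)/N(S)$ is simply connected.

Choose a vertex $t_0\in T_0(S)$. Since $T_\bullet(S)$ is contractible, sending $g\in N(S)$ to the image of a path from $t_0$ to $gt_0$ defines a homomorphism $N(S)\to\pi_1(T_\bullet(S)/N(S))$. It is surjective because edge paths can be lifted one edge at a time. Now let $g\in I(S)$. By Lemma \ref{lem:model}(3) and the projectivity of $S$, there is a $t\in T_0(S)$ with $gt=t$. If $\gamma$ is a path from $t_0$ to $t$, then $\gamma$ followed by the reverse of $g\gamma$ is a path from $t_0$ to $gt_0$ with nullhomotopic image. So the homomorphism kills the generators of $N(S)$.
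\end{proof}

\subsection{Subgroups generated by finitely many inertia elements}\label{subsec:fg}

The next proposition is the only place where we use the AF hypothesis.

\begin{proposition}\label{prop:fg}
Assume that $X$ is AF. Let $H\subset G$ be the closed subgroup generated by finitely many elements $c_1,\dots,c_m\in I$. Then $\Hh^i(X_H,\FF_\ell)=0$ for all primes $\ell$ and all $i>0$, and $\Cont(T_\bullet/H,\ZZ)$ is a resolution of $\ZZ$.
\end{proposition}

\begin{proof}
Choose points $y_j\in\bar X$ with $c_j\in I_{y_j}$. Let $\Sigma\subset X_H$ consist of their images and the generic point.

First let $U\subset X_H$ be an affine open containing $\Sigma$, and let $\alpha\in\Hh^i(U,\FF_\ell)$ with $i>0$. By Proposition \ref{prop:moving}, $\alpha$ vanishes on a $\Sigma$-cover $V\to U$. Its generic fiber is \'etale and nonempty, so it has a $K^s$-point. The preimage $\bar U\subset\bar X$ of $U$ is normal and $V\to U$ is finite, so this point extends to a $U$-morphism $v\colon\bar U\to V$. The morphisms $v$ and $v\circ c_j$ agree on the spectrum of the residue field of $y_j$. As $V\to U$ is unramified over the image of $y_j$, they agree on a neighborhood of $y_j$, and hence on the integral scheme $\bar U$. The stabilizer of $v$ in $H$ is closed and contains each $c_j$, so $v$ is $H$-invariant. It therefore descends to a section of $V\to U$. This shows that $\alpha=0$.

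Since $X_H\to X$ is affine, $X_H$ is a quasicompact AF scheme. So it has a finite cover by affine opens \emph{each of which contains $\Sigma$}. Every intersection of members of this cover is again an affine open containing $\Sigma$. Each intersection is therefore connected and has no higher cohomology. The \v{C}ech spectral sequence then identifies $\Hh^*(X_H,\FF_\ell)$ with the cohomology of a simplex.

Finally, the augmented complex $\ZZ\to\Cont(T_\bullet/H,\ZZ)$ has torsion-free terms. By what we just proved and Lemma \ref{lem:model}(2), it becomes exact after tensoring with each $\FF_\ell$ and with $\QQ$. Hence it is exact.
\end{proof}

\subsection{Assembling the universal cover}\label{subsec:families}

Solid homology is not detected on underlying anima, so it is not enough to write $N(*)$ as a union of the subgroups in Proposition \ref{prop:fg}. We need to let these subgroups vary in profinite families.

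\begin{construction}\label{con:tuples}
Let $\widehat F_m$ be the free profinite group on $m$ generators. For $w\in\widehat F_m$ and $g\in G^m$, let $w(g)\in G$ be the image of $w$ under the continuous homomorphism that sends the generators to $g_1,\dots,g_m$. The map $(w,g)\mapsto w(g)$ is continuous, as one checks in each finite quotient of $G$. For $S\in\Extr$ and a tuple $c\in I(S)^m$, let $H_c\subset G(S)$ be the image of the homomorphism
\[ \widehat F_m(S)\longrightarrow G(S),\qquad w\longmapsto\big(s\mapsto w(s)(c(s))\big). \]
A \emph{morphism of tuples} from $c\in I(S)^m$ to $c'\in I(S)^{m'}$ is an increasing injection $u\colon\{1,\dots,m\}\to\{1,\dots,m'\}$ with $c'_{u(j)}=c_j$ for all $j$. If one exists, then $H_c\subset H_{c'}$. We allow $m=0$, and we write $cd$ for the concatenation of $c$ and $d$.

For a profinite $G$-set $T$, let $\mathcal J_T(S)$ be the following category. An object is a pair $(c,\xi)$, where $c$ is a tuple and $\xi\subset T(S)$ is an $H_c$-orbit. A morphism $(c,\xi)\to(c',\xi')$ is a morphism of tuples $c\to c'$, subject to the condition $\xi\subset\xi'$. This category is functorial in $S$ and $T$.
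\end{construction}

The next lemma is where the uniform bound of Nikolov and Segal enters.

\begin{lemma}\label{lem:union}
For each $S\in\Extr$, the group $N(S)$ is the directed union of the subgroups $H_c$.
\end{lemma}

\begin{proof}
Let $c\in I(S)^m$ and $h\in H_c$. For each $s\in S$, the element $h(s)$ lies in the closed subgroup generated by $c_1(s),\dots,c_m(s)$. By Corollary \ref{cor:NS}, the continuous map $h\colon S\to G$ takes values in $I^{*\mu(m)}$. As $S$ is projective, $h$ lifts along the surjection of compact Hausdorff spaces $I^{\mu(m)}\to I^{*\mu(m)}$ given by multiplication. So $h\in N(S)$. Conversely, $H_c$ contains the entries of $c$, and $H_{cd}$ contains $H_c$ and $H_d$.
\end{proof}

\begin{lemma}\label{lem:colimit}
For each profinite $G$-set $T$ and each $S\in\Extr$, the assignment $(c,\xi)\mapsto N(S)\xi$ induces an equivalence of anima $\B\mathcal J_T(S)\isom T(S)/N(S)$.
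\end{lemma}

\begin{proof}
The map is well defined by Lemma \ref{lem:union}. Fix $t\in T(S)$, and let $\mathcal F\subset\mathcal J_T(S)$ be the full subcategory of pairs $(c,\xi)$ with $\xi\subset N(S)t$. It is nonempty, and we must show that $\B\mathcal F$ is contractible.

For a tuple $d$, let $\mathcal F_d\subset\mathcal F$ be the full subcategory of pairs $(c,\xi)$ such that $\xi$ meets $H_dt$. For such a pair we have $\xi\subset H_{cd}t$. So the inclusions of $c$ and $d$ into $cd$ define morphisms
\[ (c,\xi)\longrightarrow(cd,H_{cd}t)\longleftarrow(d,H_dt) \]
in $\mathcal F$ that are natural in $(c,\xi)\in\mathcal F_d$. Hence $\B\mathcal F_d\to\B\mathcal F$ is nullhomotopic. By Lemma \ref{lem:union}, any finite set of objects of $\mathcal F$ lies in some $\mathcal F_d$. Therefore every map from a finite complex to $\B\mathcal F$ is nullhomotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acyclic}]
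We may assume that $X$ is normal. By Proposition \ref{prop:cover}, we need to show that $\Pitilde$ is acyclic.

Let $\mathcal A_k$ be the set of chains of increasing injections
\[ \sigma=\big(\{1,\dots,m_0\}\to\{1,\dots,m_1\}\to\dots\to\{1,\dots,m_k\}\big). \]
For $\sigma\in\mathcal A_k$ and $c\in I^{m_k}$, write $c_\sigma\in I^{m_0}$ for the restriction of $c$ along the composite. Given a profinite $G$-set $T$, let $\widehat F_{m_0}$ act on $I^{m_k}\times T$ by $w\cdot(c,t)=(c,w(c_\sigma)t)$, and consider the profinite set
\[ Z_\sigma(T)=(I^{m_k}\times T)/\widehat F_{m_0}. \]
A $k$-simplex of the nerve of $\mathcal J_T(S)$ is determined by a chain $\sigma\in\mathcal A_k$, its last tuple $c\in I(S)^{m_k}$, and an $H_{c_\sigma}$-orbit in $T(S)$. By Recollection \ref{rec:quotients}, the set of $k$-simplices is therefore $\coprod_{\sigma\in\mathcal A_k}Z_\sigma(T)(S)$. Lemma \ref{lem:colimit} now gives an equivalence
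\[ T/N\simeq\colim_{[k]\in\Delta^{\mathrm{op}}}\ \coprod_{\sigma\in\mathcal A_k}Z_\sigma(T), \]
natural in $T$. It holds in presheaves on $\Extr$, and hence, after sheafifying, in condensed anima.

Apply this to the augmented simplicial $G$-set $T_\bullet\to *$ and interchange colimits. We find that $\Pitilde\to *$ is a colimit of the maps
\begin{equation}\label{eq:family}
|Z_\sigma(T_\bullet)|\longrightarrow Z_\sigma(*)=I^{m_k}.
\end{equation}
Since $\Cs$ preserves colimits, it suffices to show that it inverts each map \eqref{eq:family}. By Recollection \ref{rec:solid}, it is enough that the augmented complex
\[ \Cont(I^{m_k},\ZZ)\longrightarrow\Cont(Z_\sigma(T_\bullet),\ZZ) \]
is exact.

This is the complex of global sections of a complex of sheaves on the profinite set $I^{m_k}$, whose terms are the direct images of the constant sheaves $\ZZ$. Global sections on a profinite set are exact, so we may check exactness on stalks. Let $c\in I^{m_k}$, and let $H\subset G$ be the closed subgroup generated by the entries of $c_\sigma$. The fiber of $Z_\sigma(T_\bullet)$ over $c$ is $T_\bullet/H$. So the stalk at $c$ is the complex $\ZZ\to\Cont(T_\bullet/H,\ZZ)$, which is exact by Proposition \ref{prop:fg}.
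\end{proof}

\section{Recovering \'etale homotopy theory from the fundamental group}\label{sec:consequences}

In \S\ref{subsec:lisse} we recover cohomology and lisse complexes from the condensed fundamental group, and in \S\ref{subsec:plus} we recover the \'etale homotopy type. In \S\ref{subsec:pi2} we show that the universal cover need not be contractible.

\subsection{Recovering cohomology and lisse complexes}\label{subsec:lisse}

A condensed $\picond_1(X,\bar x)$-module $M$ defines an abelian group object over $\B\picond_1(X,\bar x)$. Its \emph{associated pro\'etale sheaf} $\mathcal M$ sends a w-contractible $W\to X$ to the group of sections of $M$ over $\pi_0(W)=\Picond(W)$.

\begin{theorem}\label{thm:Kpi1}
Let $X$ be as in Theorem \ref{thm:acyclic}, and write $\pi=\picond_1(X,\bar x)$.
\begin{enumerate}
\item For every solid abelian group $M$ with a $\pi$-action, the natural map $\RG(\B\pi,M)\to\RG(X_{\proet},\mathcal M)$ is an equivalence.
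\item For every condensed ring $\Lambda$ whose underlying condensed group is solid, pullback defines an equivalence
\[ \Functs(\B\pi,\mathbf{Perf}_\Lambda)\isom\mathrm D_{\mathrm{lis}}(X_{\proet};\Lambda). \]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $W_\bullet\to X$ be a hypercover by w-contractibles. The complex $\mathcal M(W_\bullet)$ computes both $\RG(X_{\proet},\mathcal M)$ and $\RG(\Picond(X),M)$. So (1) follows from Theorem \ref{thm:acyclic} and Lemma \ref{lem:acyclicmaps}(2).

For (2), write $\Perf(E)=\Functs(E,\mathbf{Perf}_\Lambda)$. This functor sends colimits of condensed anima to limits. Put $\mathcal G=\Omega\Picond(X)$, and let $\Pitilde$ be the universal cover of $\Picond(X)$. The map of group objects $\mathcal G\to\pi$ has fiber $\Omega\Pitilde$. This fiber is acyclic, by Theorem \ref{thm:acyclic} and Lemma \ref{lem:serre}(2) applied to $*\to\Pitilde$.

We claim that $\Perf(\pi^k)\to\Perf(\mathcal G^k)$ is fully faithful for all $k\geq0$. Every map from some $S\in\Extr$ to $\pi^k$ lifts to $\mathcal G^k$, so the pullback of $\mathcal G^k$ to $S$ is $S\times(\Omega\Pitilde)^k$. Limits of fully faithful functors are fully faithful, so it suffices to treat the exact functor
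\[ \Perf_{\Lambda(S)}=\Perf(S)\longrightarrow\Perf\big(S\times(\Omega\Pitilde)^k\big). \]
Its source is generated by the unit under shifts, cones, and retracts. On endomorphisms of the unit it induces $\RG(S,\Lambda)\to\RG(S\times(\Omega\Pitilde)^k,\Lambda)$. This is an equivalence because $\Lambda$ is solid and $(\Omega\Pitilde)^k$ is acyclic. The claim follows.

We have $\B\pi=|\pi^\bullet|$ and $\Picond(X)=|\mathcal G^\bullet|$. The map of cosimplicial $\infty$-categories $\Perf(\pi^\bullet)\to\Perf(\mathcal G^\bullet)$ is fully faithful in each degree and an equivalence in degree $0$. It is therefore fully faithful on limits. It is also essentially surjective on limits, because every component of an object of the limit is pulled back from degree $0$. We conclude by Recollection \ref{rec:lisse}.
\end{proof}

\begin{example}[the line with a doubled origin]\label{ex:doubled}
Let $X$ be the union of two copies of $\Aff^1_\CC$ glued along $\mathbf G_m$. This is a qcqs normal integral scheme with the same function field and the same inertia groups as $\Aff^1_\CC$. By Proposition \ref{prop:cover}, the two schemes have the same condensed fundamental group $\pi$. Theorem \ref{thm:Kpi1} for $\Aff^1_\CC$ gives $\Hh^2(\B\pi,\FF_\ell)=0$, while Mayer--Vietoris gives
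\[ \Hh^2(X,\FF_\ell)\simeq\Hh^1(\mathbf G_m,\FF_\ell)\neq0. \]
So Theorems \ref{thm:acyclic} and \ref{thm:Kpi1} fail for $X$.
\end{example}

\subsection{Recovering the \'etale homotopy type}\label{subsec:plus}

We first show that the comparison map is acyclic. This does not require the AF hypothesis.

\begin{theorem}\label{thm:comparison}
Let $X$ be a qcqs, irreducible, geometrically unibranch scheme. Then the comparison map $\Picond(X)\to\Piet(X)$ is acyclic.
\end{theorem}

For the proof, say that a condensed anima $E$ has \emph{profinite homology} if $\Hs_0(E)=\ZZ$ and $\Hs_n(E)$ is a profinite abelian group for each $n>0$.

\begin{lemma}\label{lem:profinitehomology}
The following condensed anima have profinite homology.
\begin{enumerate}
\item The realization of a simplicial profinite set $Z_\bullet$, if it is connected and $\Cont(Z_\bullet,\QQ)$ is a resolution of $\QQ$.
\item A simply connected profinite anima $P$.
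\end{enumerate}
\end{lemma}

\begin{proof}
For a discrete torsion group $A$ with Pontryagin dual $A^\vee$, we have $\iRHom(A,\ZZ)\simeq A^\vee[-1]$. In case (1), the cohomology groups of $\Cont(Z_\bullet,\ZZ)$ in positive degrees are torsion. So the claim follows from Recollection \ref{rec:solid}.

Let $M$ be a profinite abelian group and $n\geq2$. The standard simplicial model of $K(M,n)$ is the cofiltered limit of the models for the finite quotients of $M$, and these have trivial rational cohomology. By (1), $K(M,n)$ has profinite homology.

Profinite abelian groups are closed under kernels, cokernels, and extensions in solid groups. They are also closed under solid Tor. Indeed, choosing free resolutions of discrete torsion groups $A$ and $A'$ and using $\prod_J\ZZ\otimes\prod_{J'}\ZZ\simeq\prod_{J\times J'}\ZZ$ \cite[Lecture VI]{Scholze} gives
\[ A^\vee\otimes A'^\vee\simeq\iRHom(A\otimes^{\mathrm L}_\ZZ A',\ZZ)[2]. \]
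Now apply Lemma \ref{lem:serre}(1) to the fiber sequences $K(\pi_nP,n)\to\tau_{\leq n}P\to\tau_{\leq n-1}P$. By induction, each $\tau_{\leq n}P$ has profinite homology. Since $\Hs_n(P)\simeq\Hs_n(\tau_{\leq n}P)$, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
We may assume that $X$ is normal and use Notation \ref{ntn:setup}. Let $\bar N\subset G$ be the closed subgroup generated by $I$, so that $G/\bar N=\piet_1(X)$. Let $E\to P$ be the map obtained from the comparison map by taking fibers over $\B(G/\bar N)$. It has the same fiber as the comparison map, and $P$ is a simply connected profinite anima. By Lemma \ref{lem:serre}(2), it suffices to show that the cone $Q$ of $\Cs(E)\to\Cs(P)$ vanishes.

If $U\subset G$ is a closed normal subgroup containing $\bar N$, then $G/U$ acts freely on $T_\bullet/U$ by Lemma \ref{lem:model}(3). So $|T_\bullet/U|$ is the fiber of $\Picond(X)\to\B(G/U)$. In particular, $E\simeq|T_\bullet/\bar N|$. By Lemmas \ref{lem:model}(2) and \ref{lem:profinitehomology}, both $E$ and $P$ have profinite homology. Hence all homology groups of $Q$ are profinite.

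If $U$ is moreover open, then $X_U\to X$ is finite \'etale and $W_\bullet\times_XX_U$ is a hypercover by w-contractibles. So $|T_\bullet/U|\simeq\Picond(X_U)$. Likewise, $\Piet(X_U)$ is the fiber of $\Piet(X)\to\B(G/U)$. We have $T_\bullet/\bar N=\lim_UT_\bullet/U$ and $P=\lim_U\Piet(X_U)$, with $U$ running over these open subgroups. Therefore $\Hh^*(P,\FF_\ell)\to\Hh^*(E,\FF_\ell)$ is the colimit of the maps
\[ \Hh^*(\Piet(X_U),\FF_\ell)\longrightarrow\Hh^*(\Picond(X_U),\FF_\ell), \]
which are isomorphisms by Recollection \ref{rec:cht}(3). Thus $\RHom(Q,\FF_\ell)=0$ for all $\ell$. A nonzero profinite abelian group has a nonzero map to some $\FF_\ell$, so $Q$ has no lowest nonzero homology group. As $Q$ is connective, it is zero.
\end{proof}

\begin{theorem}\label{thm:plus}
Let $X$ be as in Theorem \ref{thm:acyclic}, and write $\pi=\picond_1(X,\bar x)$. The comparison map factors uniquely through a map
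\[ \B\pi\longrightarrow\Piet(X). \]
This map is acyclic and exhibits $\Piet(X)$ as the profinite completion of $\B\pi$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:acyclic} and Lemma \ref{lem:acyclicmaps}(3), the map $\Picond(X)\to\B\pi$ becomes an equivalence after profinite completion. This gives the factorization and the last claim. Let $F$ and $F'$ be the fibers of $\Picond(X)$ and $\B\pi$ over a point of $\Piet(X)$. The fiber $F'$ is connected, since $\pi\to\piet_1(X,\bar x)$ is surjective. The map $F\to F'$ has the universal cover of $\Picond(X)$ as its fiber, so it is acyclic. By Lemma \ref{lem:acyclicmaps}(1) and Theorem \ref{thm:comparison}, we get $\Cs(F')\simeq\Cs(F)\simeq\ZZ$.
\end{proof}

\begin{corollary}\label{cor:homotopy}
In the situation of Theorem \ref{thm:plus}, let $\overline{\{1\}}\subset\pi$ be the closure of the identity.
\begin{enumerate}
\item For $n\geq2$, the homomorphism $\picond_n(X,\bar x)\to\piet_n(X,\bar x)$ is zero.
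\item The profinite completion of $\B\overline{\{1\}}$ is the universal cover of $\Piet(X)$.
\item We have $\piet_2(X,\bar x)\simeq\Hs_2(\B\overline{\{1\}})$. Moreover, $\piet_n(X,\bar x)$ vanishes for all $n\geq2$ if and only if $\B\overline{\{1\}}$ is acyclic.
\end{enumerate}
\end{corollary}

\begin{proof}
Claim (1) holds because $\B\pi$ is $1$-truncated. Let $P$ be the universal cover of $\Piet(X)$. By \eqref{eq:qs}, taking fibers over $\B\piet_1(X,\bar x)$ in Theorem \ref{thm:plus} gives an acyclic map $\B\overline{\{1\}}\to P$.

In the notation above, $\overline{\{1\}}=\bar N/N$. This group has no nontrivial finite quotient, because $N(*)$ is dense in $\bar N$. So the profinite completion of $\B\overline{\{1\}}$ is simply connected. Its map to $P$ is an isomorphism on $\FF_\ell$-cohomology for all $\ell$, hence an equivalence by the profinite Whitehead theorem \cite[Theorem 4.3]{AM}. This proves (2).

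Finally, suppose that $P$ is $(n-1)$-connected for some $n\geq2$. The Hurewicz theorem, applied pointwise on $\Extr$, shows that $\Hs_n(P)$ is the solidification of $\pi_n(P)$. As $\pi_n(P)$ is profinite, it is already solid. Together with $\Hs_*(\B\overline{\{1\}})\simeq\Hs_*(P)$, this gives (3).
\end{proof}

\subsection{Computation: \texorpdfstring{$\picond_2(\Aff^1_\CC)$}{the second homotopy group of the affine line} is nontrivial}\label{subsec:pi2}

We conclude by showing that already for the affine line, the acyclic universal cover is not contractible.

\begin{theorem}\label{thm:pi2}
The group $\picond_2(\Aff^1_\CC,\bar x)(*)$ is uncountable.
\end{theorem}

\begin{proof}
In this proof, classifying anima and homology are those of abstract groups. Let $G$ be the absolute Galois group of $\CC(t)$. For each $a\in\CC$, choose an inertia group $I_a\simeq\Zhat$ above $a$. By the computation in \cite[\S7.1]{HHLMMW}, the anima $E=\Picond(\Aff^1_\CC)(*)$ is obtained from $\B G$ by attaching a cone along each map $\B I_a\to\B G$.

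The Kummer characters of $t$ and $t-1$ define a continuous homomorphism $\chi\colon G\to\Zhat^2$. It maps $I_0$ and $I_1$ isomorphically onto the two factors and kills every other $I_a$. So it induces a map $E\to\B\Zhat\wedge\B\Zhat$, and hence a homomorphism
\[ \theta\colon\pi_2(E)\longrightarrow\Hh_2(\B\Zhat\wedge\B\Zhat)=\Zhat\otimes_\ZZ\Zhat. \]
We show that the image of $\theta$ contains $\lambda\otimes1-1\otimes\lambda$ for each $\lambda\in\Zhat$. This suffices: the element is nonzero unless $1$ and $\lambda$ are linearly dependent in $\Zhat\otimes_\ZZ\QQ$, so the homomorphism $\lambda\mapsto\lambda\otimes1-1\otimes\lambda$ has countable kernel.

Let $H\subset G$ be the closed subgroup generated by $I_0$ and $I_1$. Let $E_H$ be obtained from $\B H$ by attaching cones along $\B I_0$ and $\B I_1$; it maps to $E$. By Corollary \ref{cor:NS} and the van Kampen theorem, $E_H$ is simply connected. So $\pi_2(E_H)=\Hh_2(E_H)$, and the image of $\theta$ contains the image of
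\[ \Hh_2(\B H)\longrightarrow\Hh_2(\B\Zhat^2)=\textstyle\bigwedge^2_\ZZ(\Zhat^2)\longrightarrow\Zhat\otimes_\ZZ\Zhat. \]

Let $R$ be the kernel of the surjection $\chi\colon H\to\Zhat^2$. By the five-term exact sequence, the image of $\Hh_2(\B H)$ in $\bigwedge^2_\ZZ(\Zhat^2)$ is the kernel of the commutator pairing
\[ \textstyle\bigwedge^2_\ZZ(\Zhat^2)\longrightarrow R/[R,H]. \]
By Theorem \ref{thm:NS}, the subgroup $[R,H]$ is closed. So $H/[R,H]$ is a profinite central extension of $\Zhat^2$, and its commutator pairing is continuous, hence $\Zhat$-bilinear. The kernel therefore contains $(\lambda,0)\wedge(0,1)-(1,0)\wedge(0,\lambda)$, which maps to $\lambda\otimes1-1\otimes\lambda$.
\end{proof}

\end{document}
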